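# Finite-time singularities for the hydrostatic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the primitive equations with only vertical viscosity develop singularities in finite time from analytic, finite-energy data. This holds for every viscosity and every Coriolis parameter, with no-slip, Navier or stress-free walls. For nonzero Coriolis parameter we find a stable self-similar blowup of the velocity gradient on a symmetry axis. The proof extends the method of Collot, Ibrahim and Lin to a viscous system with a collapsing boundary layer.

## 1. Introduction

Let $M=\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ or $M=\mathbb R^2$. The hydrostatic Navier–Stokes equations, or primitive equations with only vertical viscosity, are

$$
V_t+V\cdot\nabla V+wV_z+\Omega V^\perp+\nabla p=\nu V_{zz},\qquad p_z=0,\qquad \nabla\cdot V+w_z=0 \tag{1}
$$

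on $M\times(0,\pi)$. Here $V=(u,v)$, $V^\perp=(-v,u)$, $\nabla$ acts on $x\in M$, $\nu>0$ and $\Omega\in\mathbb R$. We impose

$$
w|_{z=0,\pi}=0,\qquad V_z|_{z=0}=0,\qquad (V_z+\beta V)|_{z=\pi}=0,\qquad \beta\in[0,\infty]. \tag{2}
$$

The case $\beta=0$ is stress-free, and $\beta=\infty$ means the no-slip condition $V|_{z=\pi}=0$. Even reflection in $z$ gives a channel with the same condition on both walls, so two no-slip walls are covered too.

### Previous results

The primitive equations are globally well-posed with full viscosity (Cao–Titi [4]) and with only horizontal viscosity (Cao–Li–Titi [3]). In two dimensions, horizontal dissipation of any order in $(1,2]$ suffices (Lin–Tan [19]).

Without viscosity, smooth solutions break down (Cao–Ibrahim–Nakanishi–Titi [2], Wong [22], Ibrahim–Lin–Titi [16]). Collot, Ibrahim and Lin [8] found stable blowup profiles on a symmetry axis. Their result was extended to variable temperature in [15] and refined in [9]. In all these works the momentum equation is inviscid.

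System (1) has high-frequency instabilities that obstruct Sobolev well-posedness (Renardy [21]). It is locally well-posed for convex Gevrey data in two dimensions (Gérard-Varet–Masmoudi–Vicol [13]) and for analytic data (Lin–Liu–Titi [18]). For $\Omega=0$, small two-dimensional analytic data give global solutions (Paicu–Zhang–Zhang [20], and [18]). To our knowledge it has remained open whether large analytic data can produce a singularity.

The inviscid proofs do not carry over. They reduce the problem to the Proudman–Johnson equation, and Chen and Okamoto [6] proved that with viscosity its solutions are global, for no-slip or stress-free walls. The blowup for Prandtl's equation [12] takes place in a vertically unbounded domain with prescribed pressure.

### New results

Put $\mathcal E_\tau=H^1(0,\tau;L^2_z)\cap L^2(0,\tau;H^2_z)$, which embeds in $C([0,\tau];H^1_z)$. A solution is **regular** on $[0,\tau]$ if $x\mapsto V(\cdot,x,\cdot)$ is $C^1$ with values in $\mathcal E_\tau$.

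A datum is **analytic** if it is compatible with the constraints and its horizontal Fourier transform satisfies $\int e^{2\rho|k|}\|\hat V(k)\|_{H^1_z}^2dk<\infty$ for some $\rho>0$. A solution is analytic if such a bound holds locally uniformly in time. Lemma 4 shows that an analytic datum has a unique maximal analytic solution, which is regular and inherits the symmetries of the datum.

Call $V$ **odd** if it is independent of $x_2$ and odd in $x_1$. For an odd regular solution, the traces

$$a=-\partial_1u|_{x_1=0},\qquad h=-\Omega\,(\Omega+\partial_1v)|_{x_1=0}$$

solve the following closed system (Lemma 5):

$$
\begin{gathered}
a_t+wa_z-a^2-h+P(t)=\nu a_{zz},\qquad h_t+wh_z-ah=\nu h_{zz},\\
w=\int_0^za,\qquad \int_0^\pi a=0,
\end{gathered}\tag{3}
$$

$$
a_z=h_z=0\ \text{ at }z=0,\qquad a_z+\beta a=h_z+\beta(h+\Omega^2)=0\ \text{ at }z=\pi. \tag{4}
$$

The Proudman–Johnson equation is the case $h\equiv0$, which was used in [16, 8]. Our singularity is driven by $h$.

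Call $(a_0,h_0)$ **admissible** if both functions are smooth and even on $[-\pi,\pi]$, satisfy (4), and $\int_0^\pi a_0=0$. Write

$$\omega_\ell(z)=\ell+\frac{21}{20}\Big(\frac{\ell}{\ell+\pi-z}\Big)^2 .$$

**Theorem 1 (stable gradient blowup).** *There are absolute constants $\delta,C>0$ such that the following holds for all $\nu,\Omega,\beta$. Let $\Lambda\ge2|\Omega|$ be so large that $\ell_0:=10\sqrt{\nu/\Lambda}\le\delta$. Let*

$$a_0=\Lambda(\cos z+\tilde a),\qquad h_0=\Lambda^2\big(\tfrac12(1+\cos z)+\tilde h\big)$$

*be admissible, with*

$$\|(\tilde a,\tilde h)\|_{C^4[0,2]}<\delta\ell_0,\qquad |\tilde a|,|\tilde h|<\omega_{\ell_0}\ \text{ on }[0,\pi]. \tag{5}$$

*(a) The solution of (3)–(4) blows up at a time $T\le3/\Lambda$. For $t<T$ and $z\in[0,\pi]$,*

$$\Big|\frac{T-t}{2}\,a-\cos z\Big|+\Big|\frac{(T-t)^2}{2}\,h-(1+\cos z)\Big|\le C\,\omega_{\sqrt{\nu(T-t)}}(z). \tag{6}$$

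*(b) Let $\Omega\ne0$. No odd solution of (1)–(2) with these initial traces is regular on $[0,T]$. In particular, the analytic solution on $\mathbb T^2$ with datum $V_0=-\sin x_1\,(a_0,\ \Omega+h_0/\Omega)$ has lifespan at most $T$.*

Condition (5) is $C^4$-open among admissible data. To see that it can be satisfied, take $\psi\in C_c^\infty([0,3))$ with $\psi=1$ near $0$, $|\psi|\le1$ and $\int\psi=0$. Then $\tilde a=\psi((\pi-|z|)/\ell_0^2)$ and $\tilde h=-(\Omega/\Lambda)^2\tilde a$ work for every $\beta$.

With stress-free walls, the Coriolis force is not needed, and arbitrarily small perturbations of steady flows break down. We treat two geometries together:

- **Parallel flows ($j=0$).** Here $M=\mathbb T^2$, $r=x_1$, and $V$ is independent of $x_2$ and has zero mean.
- **Axisymmetric flows ($j=1$).** Here $M=\mathbb R^2$, $r=|x|>0$, and $(u,v)$ denote the radial and azimuthal components.

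Every flow $(0,v_*(r))$ in these classes is steady when $\beta=0$. Its Rayleigh discriminant is

$$\mathcal R=(\Omega+2jv_*/r)(\Omega+v_*'+jv_*/r).$$

**Theorem 2 (centrifugal instability leads to breakdown).** *Let $\beta=0$ and $\mathcal R(r_0)<-\nu^2$. Let $(u_0,v_0)=(\phi(r)\cos z,\ v_*(r))$ be a smooth datum with $\phi(r_0)=0$ and $\phi'(r_0)<0$. There are $T<\infty$ and a function $A(t)\sim2/(T-t)$ such that every regular solution with this datum and symmetry satisfies*

$$u_r(t,r_0,z)=-A(t)\cos z.$$

*Hence no such solution is regular on $[0,T]$.*

For example, take any $\Omega\in\mathbb R$, any $\epsilon>0$ and $|\Gamma|\ge4\sqrt{\nu^2+\Omega^2}$. The analytic solution with datum

$$V_0=e^{-|x|^2/2}\big(\Gamma x^\perp+\epsilon(4-|x|^2)\,x\cos z\big)$$

has finite lifespan, because $\mathcal R(2)=\Omega^2-4e^{-4}\Gamma^2<-\nu^2$.

A different, weaker singularity occurs in all cases, including the two-dimensional non-rotating no-slip problem of [13, 20].

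**Theorem 3 (loss of smoothness).** *For all $\nu,\Omega,\beta$ there are $\tau>0$ and an $x_2$-independent analytic solution on $[0,\tau)$, with $M=\mathbb T^2$, such that*

$$\lim_{t\uparrow\tau}\|V(t)\|_{H^s_xL^2_z}=\infty\quad\text{for every }s>1 .$$

*If $\Omega=0$, one can take $v\equiv0$.*

**Scope.** As in [8, 9], the finite-energy solutions in Theorems 1 and 2 could lose regularity elsewhere before time $T$. The infinite-energy solution $V=-x_1(a,\ \Omega+h/\Omega)$ exists exactly up to $T$ and realizes (6). The solution in Theorem 3 has finite energy and is analytic up to its singular time. For $\Omega=0$, we do not decide whether the gradient itself can blow up in two dimensions or with no-slip walls.

**Method.** Theorem 1 uses the key idea of [8]. Modulation parameters make the remainder vanish to high order at the repelling stagnation point. The outgoing flow then damps it nearby, and a maximum principle carries the decay outward.

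Viscosity adds two difficulties. It brings higher derivatives into the modulation equations, and it creates a boundary layer as large as the profile. We handle the first with the operator $\partial^3+\partial$, which annihilates the modulated profiles, and the second with an explicit barrier.

Trigonometric solutions of related systems appear in [7, 5], and the stability of $\cos z$ for the inviscid Proudman–Johnson equation is proved by comparison arguments in [10]. Theorem 2 uses an invariant vertical line, as in [22]. Theorem 3 combines the instability of [21] with the vortex-sheet idea of Duchon–Robert [11] and Caflisch–Orellana [1].

## 2. Preliminaries

**Lemma 4.** *An analytic datum has a unique maximal analytic solution. It is regular on compact time intervals. It is invariant under each translation or rotation of $M$ that preserves the datum.*

*Proof.* Write $\|\cdot\|$ for the $L^2(0,\pi)$ norm. Let $\Pi_k$ be the orthogonal projection onto

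$$H_k=\Big\{F\in L^2(0,\pi;\mathbb C^2):\ k\cdot\int_0^\pi F=0\Big\}.$$

Let $S_k\ge0$ be the self-adjoint operator on $H_k$ with form $\nu\|F'\|^2+\nu\beta|F(\pi)|^2$. For $\beta=\infty$, the last term is replaced by the constraint $F(\pi)=0$. Compatibility of a datum means that $\hat V_0(k)$ lies in the form domain.

Set $\mathcal A_kF=S_kF+\Omega\Pi_kF^\perp$. Then (1)–(2) reads

$$\partial_t\hat V+\mathcal A_k\hat V=-\Pi_k\widehat{N(V,V)},\qquad N(V,\tilde V)=V\cdot\nabla\tilde V-\Big(\int_0^z\nabla\cdot V\Big)\tilde V_z .$$

The Coriolis term is bounded and skew-adjoint, so $e^{-t\mathcal A_k}$ is a contraction on $H_k$. Uniformly in $k$ and $t\le1$, it is bounded on the form domain and maps $L^2$ to $H^1$ with norm at most $Ct^{-1/2}$.

Put $|F|_k=\|F\|_{H^1}+|k|\|F\|$. Since $H^1(0,\pi)\subset L^\infty$,

$$\|\widehat{N(V,\tilde V)}(k)\|\le C\int|\hat V(k-l)|_{k-l}\,|\hat{\tilde V}(l)|_l\,dl. \tag{7}$$

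For $\tau\le1$ and $\lambda\tau\le\rho$, define

$$\|V\|_*=\Big\|(1+|k|)^2\sup_{t\le\tau}e^{(\rho-\lambda t)|k|}|\hat V(t,k)|_k\Big\|_{L^2(dk)} .$$

We have $\int_0^\tau e^{-\lambda t|k|}(t^{-1/2}+|k|)\,dt\le2\sqrt\tau+1/\lambda$. By (7) and Young's inequality, the bilinear Duhamel term has norm at most $C(\sqrt\tau+1/\lambda)\|V\|_*\|\tilde V\|_*$. Choose $\rho$ small, then $\lambda$ large, then $\tau$ small. The contraction principle gives a solution.

For any analytic solution, (7) and Cauchy–Schwarz give $\sup_t\|\hat N(t,k)\|\le Ce^{-\rho'|k|}$ on compact time intervals. By Duhamel's formula, $\|V\|_*$ is finite for small $\rho$, even with $\lambda=0$. The bilinear estimate with $\lambda$ large then gives uniqueness, and hence the symmetries. Regularity follows from maximal $L^2$ regularity for each $S_k$. ∎

The same proof applies in the reflected channel.

System (3)–(4) is a semilinear parabolic equation for $(a,h+\Omega^2)$, with linear part $S_{(1,0)}$ and a nonlinearity that is locally Lipschitz from $H^1$ to $L^2$. We use three standard consequences [14, Ch. 3].

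- It has a unique maximal solution, which belongs to $\mathcal E_\tau$ for each $\tau$ below the lifespan. For every $t>0$ the solution lies in $H^2$ and satisfies (4).
- The solution continues as long as $a$ and $h$ are bounded, since the nonlinearity then grows at most linearly in the $H^1$ norm.
- For admissible data, apply interior parabolic regularity to the even extensions of $a+\int_0^tP$ and $h$. It shows that $a-a(t,0)$, $h$ and all their $z$-derivatives are $C^1$ for $|z|<\pi$, up to $t=0$.

In the two symmetry classes, (1) becomes

$$
\begin{aligned}
u_t+uu_r+wu_z-(\Omega+jv/r)v+p_r&=\nu u_{zz},\\
v_t+wv_z+(\Omega+v_r+jv/r)u&=\nu v_{zz},\qquad w_z=-u_r-ju/r .
\end{aligned}\tag{8}
$$

**Lemma 5.** *Suppose a regular solution of (8) has $u=0$ on $r=r_0$, and $v$ is independent of $(t,z)$ there. Then*

$$a=-u_r|_{r_0},\qquad h=-(\Omega+2jv/r)(\Omega+v_r+jv/r)|_{r_0}$$

*solve (3). For an odd solution and $r_0=0$, they also satisfy (4).*

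*Proof.* Take difference quotients of the first two equations of (8) at $r_0$. The factors $u,u_z,v_z$ vanish there, so only continuity of $u_r,v_r,w$ is needed. On this line $w_z=a$, and $\partial_r[(\Omega+jv/r)v]$ equals $-h$ plus a constant. The pressure quotient is independent of $z$, and it converges because all the other terms do. This gives (3). Differentiating (2) gives (4). ∎

Thus Theorem 1(b) follows from Theorem 1(a), since a solution that is regular on $[0,T]$ has bounded traces.

## 3. Proof of Theorem 1(a)

In this section all constants are absolute, and $o(1)$ denotes a quantity that tends to zero uniformly as $\delta\to0$. We write $If=\int_0^yf$.

### 3.1. Modulation

As long as $a_{zz}(t,0)<0$, define $\kappa>0$, $A>0$ and $m$ by

$$(\kappa^2)'=-2a(t,0)\kappa^2-2a_{zz}(t,0),\quad\kappa(0)=1,\qquad A=-\frac{a_{zz}(t,0)}{\kappa^2},\qquad m=\frac{a(t,0)}A-1 .$$

Then $\kappa'=-mA\kappa$. Introduce

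$$y=\kappa z,\qquad s=\int_0^tA,\qquad L=\pi\kappa,\qquad\mu=\frac{\nu\kappa^2}A,\qquad\ell=10\sqrt\mu,\qquad\sigma=\frac{A_s}A,$$

and decompose

$$a=A(m+f),\quad f=\cos y+\varepsilon,\qquad h=A^2g,\quad g=b+c\cos y+\eta .$$

Choose $b(s)$ and $c(s)$ so that $\eta=\eta_{yy}=0$ at $y=0$. By construction $\varepsilon=\varepsilon_{yy}=0$ there as well. Both remainders are even in $y$.

Put $W=If$ and $\mathcal T=\partial_s+W\partial_y-\mu\partial_y^2$. On $0<y<L$, system (3) becomes

$$\mathcal Tf+(\sigma-2m)f-f^2-g+\tilde P(s)=0,\qquad\mathcal Tg+(2\sigma-m)g-fg=0. \tag{9}$$

The constraint $\int a=0$ and the definition of $\ell$ give

$$L_s=-mL=W(L)=\sin L+I\varepsilon(L),\qquad\ell_s/\ell=-m-\sigma/2. \tag{10}$$

Define

$$\xi=(\partial_y^3+\partial_y)\varepsilon,\qquad\zeta=(\partial_y^3+\partial_y)\eta,\qquad e_1=\mu\xi_y(s,0),\qquad e_2=\mu\zeta_y(s,0).$$

At $y=0$ we have $(f,f_{yy},f_{yyyy})=(1,-1,1+\xi_y)$ and $(g,g_{yy},g_{yyyy})=(b+c,-c,c+\zeta_y)$. Evaluating (9) and its second derivative there gives $\tilde P=1+b+e_1$ and

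$$
\begin{gathered}
\sigma=c+2m-\mu-e_1,\\
b_s=c-(2\sigma-m)b+e_2,\qquad c_s=b-(2\sigma-m+\mu)c-e_2 .
\end{gathered}\tag{11}
$$

Substituting back into (9), we obtain

$$
\begin{aligned}
\mathcal T\varepsilon+(\sigma-2m-2\cos y-\varepsilon)\varepsilon&=\eta+\sin y\,I\varepsilon-e_1(1-\cos y),\\
\mathcal T\eta+(2\sigma-m-\cos y-\varepsilon)\eta&=(b+c\cos y)\varepsilon+c\sin y\,I\varepsilon-e_2(1-\cos y).
\end{aligned}\tag{12}
$$

Next apply $\partial_y^3+\partial_y$ to (9). Since $W_y=f$ and $f_{yy}+f=I\xi$, the result is

$$
\begin{aligned}
\mathcal T\xi+(\sigma-2m+f)\xi&=\zeta+2f_y\,I\xi,\\
\mathcal T\zeta+(2\sigma-m+2f)\zeta&=g\xi+2g_y\,I\xi .
\end{aligned}\tag{13}
$$

### 3.2. Bootstrap assumptions

Set

$$d=1-y^2,\qquad\Phi=\frac y{d^4},\qquad\chi=\frac{\ell}{\ell+L-y},$$

$$\Psi=\Psi_1+\Psi_2,\qquad\Psi_1=\ell e^{10y},\qquad\Psi_2=\tfrac{11}{10}\chi^2 .$$

Assume that on an interval $[0,s_1]$:

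- **(B1)** $|\xi|,|\zeta|\le\ell\Phi$ for $0\le y\le\sqrt{1-\ell^2}$.
- **(B2)** $|\varepsilon|,|\eta|\le\Psi$ for $0\le y\le L$.
- **(B3)** $|L-\pi|+|b-\frac12|+|c-\frac12|\le\ell^{1/2}$ and $\ell\le2\ell_0$.

We will improve each bound strictly.

At $s=0$ we have $L=\pi$. By (5), the quantities $A/\Lambda-1$, $m$, $b-\frac12$, $c-\frac12$, $\varepsilon-\tilde a$, $\eta-\tilde h$ and $\|(\varepsilon,\eta)\|_{C^4[0,2]}$ are all $O(\delta\ell_0)$. So (B2) and (B3) hold strictly at $s=0$. Since $\xi$ and $\zeta$ are odd, we also have $|\xi|,|\zeta|\le C\delta\ell_0y\le\frac34\ell\Phi$ at $s=0$.

### 3.3. The parameters

By (B1), $|e_1|,|e_2|\le\mu\ell$. By (B2),

$$|I\varepsilon|\le I\Psi\le\tfrac1{10}\Psi_1+\tfrac{11}{10}\ell\chi\le C\ell. \tag{14}$$

Now (10), (11) and (B3) give

$$m=o(1),\qquad\sigma=\tfrac12+o(1),\qquad\ell_s/\ell=-\tfrac14+o(1). \tag{15}$$

In particular $A$ increases and $\ell$ decreases.

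Suppose $X_s=-\gamma X+O(\ell)$ with $\gamma(s)\ge\frac12$ and $X(0)=O(\ell_0)$. Then (15) shows that $X/\ell$ stays bounded. We apply this three times. First,

$$(L-\pi)_s=-(1+o(1))(L-\pi)+O(\ell),$$

so $L-\pi=O(\ell)$. Hence $m=O(\ell)$ and $\sigma=c+O(\ell)$. Then (11) becomes

$$b_s=-2c\,(b-\tfrac12)+O(\ell),\qquad c_s=-(1+2c)(c-\tfrac12)+(b-\tfrac12)+O(\ell).$$

Therefore

$$|L-\pi|+|m|+|b-\tfrac12|+|c-\tfrac12|+|\sigma-\tfrac12|\le C\ell. \tag{16}$$

This improves (B3).

### 3.4. The interior estimate

We first prove the crude bound

$$|\xi|+|\zeta|\le C\mu^{-3}\qquad\text{for }\tfrac12\le y\le1. \tag{17}$$

We use the local gradient estimate for $U_\theta-U_{YY}+\gamma U_Y=F$ with bounded $\gamma$. In a smaller backward cylinder,

$$|U_Y|\le C(\sup|U|+\sup|F|).$$

If the cylinder is cut off by the initial time, the $C^2$ norm of the datum is added on the right. This follows from the local $W^{2,1}_p$ estimates [17, Ch. IV, §10].

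Fix $(\bar s,\bar y)$ and let $\bar\mu=\mu(\bar s)$. Use the variables $Y=(y-\bar y)/\bar\mu$ and $\theta=\bar\mu^{-2}\int_{\bar s}^s\mu$. For $s\le\bar s$ we have $\mu\ge\bar\mu$. So (9) takes the above form with $U=(f,g)$ bounded,

$$\gamma=(\bar\mu/\mu)W,\qquad\gamma_Y=(\bar\mu^2/\mu)f,$$

and $F$ a polynomial in $U$ whose coefficients are bounded functions of time. Apply the estimate successively to $U$, $U_Y$ and $U_{YY}$ on shrinking cylinders. Each source is bounded by the previous steps, and the datum is bounded in $C^4$. This bounds $U_Y$ and $U_{YYY}$, and proves (17).

Now consider the region of (B1), where $d\ge\ell^2=100\mu$. The vanishing conditions give

$$\varepsilon_y=\int_0^y\sin(y-y')\,\xi(y')\,dy',$$

and likewise for $\eta_y$ and $\zeta$. Integrating (B1), we get

$$|I\xi|\le\tfrac\ell6(d^{-3}-1)\le\tfrac12\ell y^2d^{-3},\qquad|\varepsilon_y|,|\eta_y|\le\tfrac18\ell yd^{-2}. \tag{18}$$

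Hence $|f_y|,|g_y|\le y+\frac18\ell yd^{-2}$. Also $\varepsilon,\eta=O(\ell)$ here by (B2), so $|g|\le1+o(1)$. Both right sides of (13) are therefore bounded in absolute value by

$$\big(1+o(1)+2y^2/d\big)\,\ell\Phi. \tag{19}$$

On $[0,1]$ we have $W=\sin y+O(\ell y)\ge0.8y$. Since $\cos1>\frac12$, both zeroth-order coefficients in (13) are at least $1$. Moreover,

$$\frac{\Phi'}\Phi=\frac1y+\frac{8y}d,\qquad\mu\frac{\Phi''}\Phi=\mu\Big(\frac{24}d+\frac{80y^2}{d^2}\Big)\le o(1)+(0.8+o(1))\frac{y^2}d,$$

where we used $1/d=1+y^2/d$. Together with (15), this gives

$$(\mathcal T+1)(\ell\Phi)\ge\big(\tfrac32+5y^2/d\big)\ell\Phi .$$

Comparing with (19), we see that $\frac34\ell\Phi$ is a supersolution of the scalar equations for $\pm\xi$ and $\pm\zeta$.

It dominates these functions at $s=0$ and at $y=0$. On the remaining boundary $d=\ell^2$, it is at least $\frac12\ell^{-7}$, while (17) gives $|\xi|+|\zeta|\le C\ell^{-6}$. The maximum principle yields

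$$|\xi|,|\zeta|\le\tfrac34\ell\Phi .$$

This improves (B1). The improvement persists for a short time, because $\xi/\Phi$ and $\zeta/\Phi$ are continuous up to $y=0$.

### 3.5. The exterior estimate and the boundary layer

On $[0,\frac12]$, (18) gives $|\varepsilon|,|\eta|\le\ell/2<\Psi$. Suppose that $\pm\varepsilon=\Psi$ or $\pm\eta=\Psi$ at a point with $s>0$ and $y>\frac12$. We derive a contradiction.

**Contact at the wall.** At $y=L$ we have $\Psi>\frac{11}{10}$ and $\Psi_y>2/\ell$. By (16),

$$\frac aA=-1+\varepsilon+o(1),\qquad\frac{h+\Omega^2}{A^2}=\eta+\frac{\Omega^2}{A^2}+o(1),\qquad\frac{\Omega^2}{A^2}\le1 .$$

If $\pm\varepsilon=\Psi$, then $\pm a>0$, which is impossible for $\beta=\infty$. For $\beta<\infty$, (B2) forces $\pm\varepsilon_y\ge\Psi_y$. Then $\pm a_z>0$ as well, contradicting (4). The same argument applies to $\eta$, with $h+\Omega^2$ in place of $a$.

**Contact in $\frac12<y<L$.** Let $Q=\frac85+2\cos y$. At the contact point, $\mathcal T\Psi\le\pm\mathcal T\varepsilon$ or $\mathcal T\Psi\le\pm\mathcal T\eta$. Use (12), (B2) and $|\varepsilon|\le\frac{11}{10}+o(1)$. In either case,

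$$\mathcal T\Psi\le(Q+o(1))\Psi+|\sin y|\,I\Psi. \tag{20}$$

For $\eta$, the coefficient obtained is $\frac35+\frac32\cos y$, which is at most $Q$.

We now show that (20) is false. Since $|\sin y|\,\chi\le|L-\pi|+\ell$, (14) gives

$$|\sin y|\,I\Psi\le\big(\tfrac1{10}|\sin y|+o(1)\big)\Psi_1 .$$

On $[\frac12,\pi]$, the function $9.9\sin y-2\cos y$ is positive and concave, with endpoint values at least $2$. Using $L=\pi+o(1)$, we get

$$
\begin{aligned}
(\mathcal T-Q)\Psi_1-|\sin y|\,I\Psi&\ge\big(9.9\sin y-2\cos y-1.85+o(1)\big)\Psi_1\\
&\ge(0.15+o(1))\Psi_1 .
\end{aligned}\tag{21}
$$

For the layer term, use $\chi_y=\chi^2/\ell$, $\mu=\ell^2/100$ and $L_s=W(L)$. They give the identity

$$\frac{\mathcal T\Psi_2}{\Psi_2}=2(1-\chi)\Big(\frac{\ell_s}\ell-\frac1{L-y}\int_y^Lf\Big)-0.06\,\chi^2. \tag{22}$$

The right side is bounded. If $L-y\ge\ell^{1/4}$, then $\Psi_2=O(\ell^{3/2})$. So both $\Psi_2$ and $(\mathcal T-Q)\Psi_2$ are $o(1)\Psi_1$ there.

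If $L-y\le\ell^{1/4}$, then $\cos y=-1+o(1)$ and $Q=-0.4+o(1)$. The average of $\chi^2$ over $[y,L]$ equals $\chi(y)$. Hence (B2) and (22) give

$$\frac{\mathcal T\Psi_2}{\Psi_2}\ge2(1-\chi)\big(\tfrac34-\tfrac{11}{10}\chi\big)-0.06+o(1)\ge-0.12+o(1),$$

because the quadratic has minimum $-49/880$. Thus $(\mathcal T-Q)\Psi_2\ge(0.28+o(1))\Psi_2$ there.

Adding (21), we obtain in both regions

$$(\mathcal T-Q)\Psi-|\sin y|\,I\Psi\ge\tfrac1{10}\Psi .$$

This contradicts (20), so (B2) holds strictly.

### 3.6. Conclusion

While the bounds hold, $\kappa$ is near $1$ and $A\ge A(0)$. So $a_{zz}(t,0)=-\kappa^2A$ stays away from zero. By continuity, the decomposition and (B1)–(B3) persist over the whole lifespan $[0,T)$.

Since $A'=\sigma A^2\ge0.4A^2$, we have $T\le3/\Lambda$. Since $|a|\le CA$ and $|h|\le CA^2$, the continuation criterion forces $A\to\infty$ as $t\to T$.

By (16), $(1/A)'=-\frac12+O(\ell)$, and $\ell^2$ is comparable to $\nu/A$. Integrating back from $T$ shows first that $\ell$ is comparable to $\sqrt{\nu(T-t)}$, and then that

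$$A=\frac2{T-t}\Big(1+O\big(\sqrt{\nu(T-t)}\big)\Big).$$

Now (B2), (16) and $L-y=\kappa(\pi-z)$ give (6). ∎

## 4. Proof of Theorem 2

**The line $r=r_0$ is invariant.** We first note that $\int_0^\pi u\,dz=0$. For $j=1$, this follows from incompressibility and regularity at the origin. For $j=0$, the integral is independent of $x$. It vanishes because the total momentum $J$ satisfies $J'+\Omega J^\perp=0$ and $J(0)=0$.

Let $Z=(u,\ v-v_*(r_0))|_{r=r_0}$. By (8),

$$Z_t+wZ_z+\mathcal MZ+(q(t),0)=\nu Z_{zz},$$

with a bounded matrix $\mathcal M$, Neumann conditions and $Z(0)=0$. The term $(q,0)$ is orthogonal to $Z$ in $L^2(0,\pi)$. The energy estimate and Gronwall's inequality give $Z\equiv0$.

**Reduction to an ODE.** By Lemma 5, the traces solve (3) with Neumann conditions. By uniqueness, $a=A\cos z$ and $h=B+E\cos z$, where

$$A'=E-\nu A,\qquad E'=AB-\nu E,\qquad B'=AE .$$

The initial values are $A(0)=-\phi'(r_0)>0$, $E(0)=0$ and $B(0)=B_0=-\mathcal R(r_0)>\nu^2$. For $t>0$ we have $A,E>0$, and $B$ increases. Moreover,

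$$A''+2\nu A'=(B-\nu^2)A,\qquad(B-A^2/2)'=\nu A^2. \tag{23}$$

**Blowup.** Suppose $A'\le0$ throughout the lifespan. Then $A$ and $E\le\nu A$ are bounded, so the solution is global. This contradicts

$$(E+\sqrt{B_0}\,A)'\ge(\sqrt{B_0}-\nu)(E+\sqrt{B_0}\,A).$$

Hence $A'(t_1)>0$ for some $t_1$. By (23), for $t\ge t_1$ we have $A'>0$ and $B-\nu^2\ge\gamma A^2$ with some $\gamma>0$.

For small $\theta>0$, the function $X=A'-\theta A^2$ is positive at $t_1$ and satisfies

$$X'+(2\nu+2\theta A)X\ge\big(\gamma-2\theta^2-2\nu\theta/A\big)A^3\ge0 .$$

So $A'\ge\theta A^2$, and the lifespan $T$ is finite. The equations for $(B,E)$ are linear given $A$, so $A\to\infty$ as $t\to T$.

Finally, $\int_{t_1}^tA^2\le A/\theta$, so (23) gives $B\sim A^2/2$. Integrating

$$(e^{4\nu t}A'^2)'=2e^{4\nu t}(B-\nu^2)AA'$$

yields $A'\sim A^2/2$. Hence $A\sim2/(T-t)$. ∎

## 5. Proof of Theorem 3

We perturb an unstable shear flow and prescribe the growing modes at the final time. We use the notation of Lemma 4, with frequencies $(k,0)$, $k\in\mathbb Z$. For $k\ne0$, the objects $H_k,\Pi_k,S_k,\mathcal A_k$ do not depend on $k$, and we drop the index.

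**Step 1. An unstable shear.** For $U=\operatorname{sgn}(z-\pi/2)$ and $\operatorname{Im}c>0$,

$$\int_0^\pi\frac{dz}{(U-c)^2}=\pi\frac{1+c^2}{(1-c^2)^2},$$

which vanishes at $c=i$. By Hurwitz's theorem, the integral also has a zero $c$ with $\operatorname{Im}c>0$ for some real $U\in C_c^\infty(0,\pi)$ that is close to this step function in $L^1$. Fix this $U$ and $c$.

Write $V=(U,0)+\varphi$. For $k\ge1$, the equation is

$$\partial_t\hat\varphi_k=kG_{1/k}\hat\varphi_k-\Pi\widehat{N(\varphi,\varphi)}_k,$$

where $G_\epsilon=D_\epsilon+K$ and

$$D_\epsilon F=-i\Pi(UF)-\epsilon\mathcal AF,\qquad KF=i\Pi\Big(U'\int_0^zF_1,\ 0\Big).$$

The operator $K$ is compact. By dissipativity, $\|(\sigma-D_\epsilon)^{-1}\|\le1/\operatorname{Re}\sigma$ for $\operatorname{Re}\sigma>0$ and $\epsilon\ge0$. By the analytic Fredholm theorem, the spectrum of $G_\epsilon$ in this half-plane consists of isolated eigenvalues.

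Let $\psi=(U-c)\int_0^z(U-c)^{-2}$. Then $\psi(0)=\psi(\pi)=0$ and $(U-c)\psi'-U'\psi=1$. So $(\psi',0)$ is an eigenvector of the bounded operator $G_0$, with eigenvalue $\sigma_0=-ic$ and $\operatorname{Re}\sigma_0>0$. Choose $\lambda,\gamma>0$ so that the strip

$$\Sigma=\{|\operatorname{Re}\sigma-\lambda|\le\gamma\}$$

lies in $\{0<\operatorname{Re}\sigma<\operatorname{Re}\sigma_0\}$ and misses the spectrum of $G_0$.

**Step 2. Uniform resolvent bounds.** For $F\in\operatorname{Dom}S$,

$$(\sigma-D_\epsilon)^{-1}(\sigma-D_0)F-F=O(\epsilon).$$

By density, $(\sigma-D_\epsilon)^{-1}\to(\sigma-D_0)^{-1}$ strongly. Since $K$ is compact, $(\sigma-D_\epsilon)^{-1}K$ converges in norm, locally uniformly in $\operatorname{Re}\sigma>0$. Now use the factorization

$$\sigma-G_\epsilon=(\sigma-D_\epsilon)\big(1-(\sigma-D_\epsilon)^{-1}K\big).$$

It shows that $(\sigma-G_\epsilon)^{-1}$ is uniformly bounded for small $\epsilon$, and converges strongly, on compact subsets of the half-plane that miss the spectrum of $G_0$. This has two consequences.

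First, the Riesz projections for a small circle around $\sigma_0$ converge strongly to a nonzero projection. So for all large $k$, the operator $G_{1/k}$ has an eigenvalue $\sigma_k=O(1)$ with $\operatorname{Re}\sigma_k>\lambda$. Let $E_k$ be a unit eigenvector. Pairing the eigenvalue equation with $E_k$ gives $\|E_k\|_{H^1}\le C\sqrt k$.

Second, $G_\epsilon+\epsilon S$ is uniformly bounded and $\|(\sigma+\epsilon S)^{-1}\|\le1/|\sigma|$. A Neumann series therefore handles large $|\sigma|$. For small $\epsilon$, the resolvent identity gives

$$\big\|(\sigma-G_\epsilon)^{-1}-(\sigma+\epsilon S)^{-1}\big\|\le C|\sigma|^{-2}\qquad\text{on }\Sigma. \tag{24}$$

Let $\Gamma_\epsilon(t)$ be the inverse Fourier transform of $\omega\mapsto(\lambda+i\omega-G_\epsilon)^{-1}$. It equals $\mathbf 1_{t>0}e^{-t(\lambda+\epsilon S)}$ plus the transform of the difference in (24). Shifting the contour to either edge of $\Sigma$ gives

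$$\|\Gamma_\epsilon(t)\|\le Ce^{-\gamma|t|}.$$

Fix $k_0$ so that all these facts hold for $\epsilon=1/k$ with $k\ge k_0$.

**Step 3. A right inverse.** For $\tau\le1$ and real fields whose Fourier coefficients are continuous in time, set

$$\|\varphi\|_X=\sum_k\sup_{0\le t\le\tau}e^{\lambda(\tau-t)|k|}|\hat\varphi_k(t)|_k .$$

Define $\|\cdot\|_Y$ in the same way, with the $L^2$ norm in place of $|\cdot|_k$. By (7), $N$ is bounded from $X\times X$ to $Y$.

We construct a linear map $\mathcal S:Y\to X$, bounded uniformly in $\tau$, such that $\varphi=\mathcal Sg$ solves the linearized equations with sources $\Pi_k\hat g_k$, and

$$\langle\hat\varphi_k(\tau),E_k\rangle=0\qquad(k\ge k_0). \tag{25}$$

For $0\le k<k_0$, solve forward from zero data. Define the negative modes by conjugation.

For $k\ge k_0$, extend $\tilde g=e^{\lambda k(\tau-t)}\Pi\hat g_k$ by zero outside $[0,\tau]$, and put

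$$F(t)=\int_{\mathbb R}\Gamma_{1/k}\big(k(t-t')\big)\,\tilde g(t')\,dt' .$$

Then $F_t=k(G_{1/k}-\lambda)F+\tilde g$ on $\mathbb R$, and $k\|F(t)\|\le C\sup\|\tilde g\|$. Consequently $\|F_t+SF\|\le C\sup\|\tilde g\|$. Duhamel's formula on $[t-1,t]$ gives $\|F(t)\|_{H^1}\le C\sup\|\tilde g\|$. Therefore

$$\hat\varphi_k(t)=e^{-\lambda k(\tau-t)}F(t)-\langle F(\tau),E_k\rangle\,e^{k\sigma_k(t-\tau)}E_k$$

solves the linearized equation, satisfies (25), and obeys the required bound.

**Step 4. The nonlinear solution.** Let $\alpha_k=2^{-n}n^{-2}$ if $k=2^n$ with $n\ge n_0$, and $\alpha_k=0$ otherwise. Here $2^{n_0}\ge k_0$. Set

$$\varphi^0=(e^{-t\mathcal A_0}-1)(U,0)+2\operatorname{Re}\sum_k\alpha_k\,e^{k\sigma_k(t-\tau)}E_k\,e^{ikx_1}.$$

The first term accounts for the zero-mode source $-\mathcal A_0(U,0)$. We have

$$\|\varphi^0\|_X\le C\Big(\sqrt\tau+\sum_kk\alpha_k\Big)\le C(\sqrt\tau+1/n_0).$$

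For $\tau$ small and $n_0$ large, the contraction principle gives a solution of

$$\varphi=\varphi^0-\mathcal SN(\varphi,\varphi)\quad\text{in }X .$$

Then $V=(U,0)+\varphi$ solves (1)–(2). The exponential weight in $X$ shows that it is analytic on $[0,\tau)$.

By (25), $\langle\hat V_k(\tau),E_k\rangle=\alpha_k$ for $k\ge k_0$. Each Fourier coefficient is continuous up to $t=\tau$. Hence, for every $n\ge n_0$,

$$\liminf_{t\uparrow\tau}\|V(t)\|_{H^s_xL^2_z}\ge 2^{n(s-1)}n^{-2}.$$

For $s>1$ the right side is unbounded in $n$. If $\Omega=0$, the whole construction can be carried out in the invariant subspace $v=0$. ∎
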